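\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\def\E{\mathbb E}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\de{\,\mathrm d}
\def\eps{\varepsilon}\def\Par{\mathsf P}\def\ALG{\mathsf{ALG}}
\def\cF{\mathcal F}\def\cE{\mathcal E}\def\cuL{\mathscr L}
\def\sG{\mathsf G}\def\sS{\mathsf S}\def\wt{\widetilde}
\def\bx{\boldsymbol x}\def\by{\boldsymbol y}\def\bz{\boldsymbol z}
\def\bu{\boldsymbol u}\def\bv{\boldsymbol v}\def\bg{\boldsymbol g}
\def\bh{\boldsymbol h}\def\bm{\boldsymbol m}\def\be{\boldsymbol e}
\def\bsig{\boldsymbol\sigma}\def\bD{\boldsymbol\Delta}\def\bom{\boldsymbol\omega}

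\title{The Iteration Complexity of Optimizing\\ Mean Field Spin Glasses with External Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the maximization of an Ising mixed $p$-spin Hamiltonian with an external field. Message passing is known to come within $\eps$ of the infimum $\ALG$ of the extended Parisi functional, provided that a minimizer exists and the solution of its PDE is supplied. Outside the zero-field Sherrington--Kirkpatrick model, the number of iterations has been an unspecified function of $\eps$.

We determine this number for every mixture and every field, with no assumption on minimizers. We give an algorithm which uses $k$ gradient evaluations, needs no oracle for the Parisi PDE, and has expected energy per spin at least $\ALG-\sqrt{\xi''(1)}/k-O(k/N)$. We then find the exact optimal energy after $k$ rounds of gradient queries, even when each round contains $o(N)$ queries. Finally we show that $(\kappa+o(1))/\eps$ rounds are necessary and sufficient to reach $\ALG-\eps$. We give a formula for $\kappa$ and prove that it is positive in every model.
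\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Mean field spin glasses, which go back to \cite{SK75}, are among the few high-dimensional non-convex functions on which the performance of optimization algorithms can be computed exactly. Much is now known about the energy that iterative algorithms can reach. This paper asks how many iterations they need to reach it.

Fix an exponentially decaying sequence $(c_p)_{p\ge2}$ of non-negative numbers, not all zero, and let $\xi(t)=\sum_pc_p^2t^p$. Given an external field $\bh\in\R^N$ and i.i.d.\ standard Gaussians $g_{i_1,\dots,i_p}$, the Hamiltonian is
\[
H_N(\bx)=\bh\cdot\bx+\wt H_N(\bx),\qquad
\wt H_N(\bx)=\sum_{p\ge2}\frac{c_p}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p=1}^Ng_{i_1,\dots,i_p}x_{i_1}\cdots x_{i_p}.
\]
The task is to maximize $H_N$ over $\Sigma_N=\{-1,1\}^N$. The limit $GS$ of $\max_{\Sigma_N}H_N/N$ is given by the Parisi formula \cite{Tal06,Pan14,AC17}.

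After Subag's work on the sphere \cite{Sub21}, Montanari \cite{Mon19} introduced incremental approximate message passing (AMP) for the Sherrington--Kirkpatrick (SK) model $\xi(t)=t^2/2$. El Alaoui, Montanari and Sellke \cite{AMS21} treated general mixtures, and Sellke \cite{Sel24} added the external field. These algorithms approach a threshold $\ALG\le GS$ when the variational problem defining $\ALG$ has a minimizer. For even mixtures, Lipschitz algorithms cannot exceed $\ALG$ \cite{HS25}. None of these results gives a sharp iteration count.

The closest work to ours is by Herman, Chakrabarti, Kim and Ozgul \cite{HCKO26}. For the zero-field SK model they find a $(1-\eps)$-approximate maximizer with $O(1/\eps)$ matrix-vector products, once $N\gtrsim\eps^{-2}\log^2(1/\eps)$. They use the full support property of the minimizer, for which see \cite{Che26,OAI26}, and oracle access to the solution of its PDE. They do not prove a lower bound. We obtain the rate $O(1/\eps)$ for every mixture and field without either hypothesis. We also prove a matching lower bound, including the leading constant, which survives massive parallelization.

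\subsection{Reaching the Algorithmic Threshold}

As in \cite{AMS21,Sel24}, let $\cuL$ be the set of right-continuous $\gamma:[0,1)\to[0,\infty)$ such that $\xi''\gamma$ is integrable and has finite variation on each $[0,t]$, $t<1$. Let $\Phi_\gamma$ solve
\begin{equation}\label{eq:pde}
\partial_t\Phi+\tfrac12\xi''(t)\big(\partial_{xx}\Phi+\gamma(t)(\partial_x\Phi)^2\big)=0,\qquad\Phi(1,x)=|x|.
\end{equation}
For a law $\mu$ on $\R$ with finite second moment, set
\[
\Par(\gamma)=\E^{h\sim\mu}[\Phi_\gamma(0,h)]-\frac12\int_0^1t\xi''(t)\gamma(t)\de t,\qquad
\ALG=\ALG(\xi,\mu)=\inf_{\gamma\in\cuL}\Par(\gamma).
\]
Restricting the infimum to non-decreasing $\gamma$ gives $GS$, and the two values agree under the no overlap gap condition of \cite{Sel24}. The result we improve is the following. Its hypothesis is called optimizability in \cite{Sel24}, where it is noted that a minimizer need not exist.

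\begin{theorem}[{\cite[Theorem 3]{Sel24}}]\label{thm:old}
Let the $h_i$ be i.i.d.\ with law $\mu$, and assume that some $\gamma_*\in\cuL$ minimizes $\Par$. Fix $\eps>0$. An AMP algorithm with $O_\eps(1)$ gradient evaluations and oracle access to $\Phi_{\gamma_*}$ finds $\bsig\in\Sigma_N$ with $H_N(\bsig)/N\ge\ALG-\eps$, with probability $1-o(1)$.
\end{theorem}

Our finite-$N$ statements concern an arbitrary deterministic $\bh$. In them $\mu$ is the empirical law of its coordinates, and $\Lambda=2+|\bh|/\sqrt N$. Constants $C,c>0$ depend only on $\xi$ unless we say otherwise. Real arithmetic, evaluating $\xi'$ or the Gaussian distribution function, and drawing a uniform or Gaussian variable each have unit cost.

\begin{theorem}\label{thm:main}
For every $\xi$, every $\bh$ and every $1\le k<N$, there is an algorithm which evaluates $\nabla H_N$ at $k$ points and outputs $\bsig\in\Sigma_N$ with
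\begin{align}
\frac{\E H_N(\bsig)}N&\ge\ALG-\frac{\sqrt{\xi''(1)}}k-\frac{Ck}N,\label{eq:mean}\\
\frac{\E|H_N(\bsig)-\E H_N(\bsig)|}N&\le C\Big(\frac kN+\frac{\Lambda+\log k}{\sqrt N}\Big).\label{eq:fluct}
\end{align}
It uses no oracle for \eqref{eq:pde}, and performs $O(Nk(k+\log\Lambda))+\mathrm{poly}(k,\Lambda,\log N)$ other operations.
\end{theorem}

Taking $k=\lfloor\sqrt N\rfloor$ gives expected energy at least $\ALG-C/\sqrt N$ in every model, uniformly in the field.

\subsection{The Optimal Number of Rounds}

A \emph{$(k,n)$-algorithm} runs for $k$ rounds. In each round it chooses a batch of points in the ball of radius $\sqrt N$ and learns $H_N$ and $\nabla H_N$ at all of them. The batch sizes are positive, fixed in advance, and sum to $n\le N$. At the end it outputs $\bsig\in[-1,1]^N$. Each choice may be any measurable function of $\bh$, the answers from earlier rounds, and an independent seed. AMP with $k$ iterations is a $(k,k)$-algorithm. The best possible performance is described by a problem about a single spin.

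\begin{definition}\label{def:scheme}
A \emph{$k$-step scheme} consists of a filtration $(\cF_j)_{j=0}^k$, a grid $0=q_0\le q_1\le\dots\le q_{k+1}=1$, and the following random variables: an $\cF_0$-measurable $h\sim\mu$; standard Gaussians $G_1,\dots,G_k$, where $G_j$ is $\cF_j$-measurable and independent of $\cF_{j-1}$; and an $\cF_k$-measurable $\sigma\in[-1,1]$. With $M_j=\E[\sigma|\cF_j]$ and $\Gamma_j=\E M_j^2$, we require
\begin{equation}\label{eq:lag}
\Gamma_{j-1}\ge q_j,\qquad1\le j\le k.
\end{equation}
Put $a_j=\sqrt{\xi'(q_j)-\xi'(q_{j-1})}$ and $b_j=\E[\sigma G_j]$. The \emph{value} of the scheme is $\E[h\sigma]+\sum_{j=1}^ka_jb_j$. The supremum of all values is denoted by $\ALG_k=\ALG_k(\xi,\mu)$.
\end{definition}

\begin{theorem}\label{thm:exact}
Every $(k,n)$-algorithm satisfies
\begin{equation}\label{eq:upper}
\E\Big(\frac{H_N(\bsig)}N-\ALG_k\Big)_+\le C\sqrt{\frac nN\log\frac{eN}n}.
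\end{equation}
For $k<N$, some $(k,k)$-algorithm outputs $\bsig\in\Sigma_N$ with
\begin{equation}\label{eq:attain}
\E\Big|\frac{H_N(\bsig)}N-\ALG_k\Big|\le\frac{C(\sqrt k+\Lambda)}{\sqrt N}.
\end{equation}
\end{theorem}

So $o(N)$ parallel queries in a round are worth no more than one. This range is the largest possible in general, since $N$ queries reveal the whole SK Hamiltonian.

To describe $\ALG_k$ for large $k$, take any $\gamma_m\in\cuL$ with $\Par(\gamma_m)\to\ALG$. We will see that a subsequence of the measures $\xi''\gamma_m\de t$ converges vaguely on $[0,1)$. Let $\nu$ be the limit, and let $w$ be the density of its absolutely continuous part. If a minimizer $\gamma_*$ exists, one may take $w=\xi''\gamma_*$.

\begin{theorem}\label{thm:sharp}
For every $\xi$ and $\mu$,
\[
\lim_{k\to\infty}k(\ALG-\ALG_k)=\kappa:=\frac12\Big(\int_0^1\sqrt{w(t)}\de t\Big)^2,
\qquad\text{and}\qquad0<\kappa\le\sqrt{\xi''(1)}.
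\]
\end{theorem}

\begin{corollary}\label{cor:rounds}
Let the $h_i$ be i.i.d.\ with law $\mu$. Let $k(\eps)$ be the least $k$ for which some sequence of $(k,o(N))$-algorithms achieves $H_N(\bsig)/N\ge\ALG-\eps$ with probability $1-o(1)$. Then $k(\eps)=(\kappa+o(1))/\eps$ as $\eps\to0$. The same holds for $(k,k)$-algorithms.
\end{corollary}

\begin{proof}
$\ALG_k$ is $1$-Lipschitz in $\mu$ for the $W_1$ distance, because a field optimally coupled to $h$ can be adjoined to $\cF_0$. Condition on $\bh$ and apply Theorem~\ref{thm:exact}. It shows that $k$ rounds suffice if $\ALG_k>\ALG-\eps$ and fail if $\ALG_k<\ALG-\eps$. Now use Theorem~\ref{thm:sharp}.
\end{proof}

The constant $\kappa$ has a simple interpretation. In continuous time, \eqref{eq:lag} becomes $\Gamma(t)\ge t$, and $\nu/2$ is the Lagrange multiplier of this constraint. With step size $\delta(t)$, the martingale must run ahead of the diagonal by $\delta(t)$, which costs $\frac12\int\delta\de\nu$. Minimizing subject to $\int\delta^{-1}=k$ gives $\delta\propto w^{-1/2}$ and cost $\kappa/k$. The main difficulty is that nothing is known in advance about $\nu$, which might be singular. We handle this with a bound on $\partial_{xx}\Phi_\gamma$ that involves only the mass of $\xi''\gamma$ on one interval (Lemma~\ref{lem:bern}).

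\begin{remark}
Our lower bounds concern query algorithms, not all polynomial time algorithms. Our algorithm replaces the Onsager term by a projection, and its non-linearities need not be Lipschitz. For zero-field SK, \cite{HCKO26} prove exponential tail bounds, whereas \eqref{eq:fluct} controls only a first moment.
\end{remark}

\section{Technical Preliminaries}

Vectors in $\R^N$ are bold, $|\cdot|$ is the Euclidean norm, and $\Pi_T$ is the orthogonal projection onto $T$.

\subsection{The Parisi PDE and a Martingale Problem}

We use two standard facts from \cite[Section 6.1]{AMS21}. First, $\Par$ is Lipschitz for the norm $\|\xi''\gamma\|_{L^1}$, so $\ALG$ is also the infimum over step functions. Second, for a step function $\gamma$ the solution $\Phi=\Phi_\gamma$ is given by the Cole--Hopf formula. It is continuous, convex and $1$-Lipschitz in $x$, and its $x$-derivatives of positive order are bounded on $[0,T]\times\R$ for each $T<1$.

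Let $B$ be a Brownian motion, $W_t=\int_0^t\sqrt{\xi''}\de B$, and $w_\gamma=\xi''\gamma$. Suppose $Y$ solves the Parisi SDE $\mathrm dY_t=w_\gamma\partial_x\Phi(t,Y_t)\de t+\mathrm dW_t$. Write $m_t,u_t,v_t$ for the first three $x$-derivatives of $\Phi$ at $(t,Y_t)$. It\^o's formula gives
\begin{equation}\label{eq:ito}
\mathrm dm=u\de W,\qquad\mathrm du=-w_\gamma u^2\de t+v\de W,\qquad\mathrm dv=-3w_\gamma uv\de t+\partial_x^4\Phi\de W.
\end{equation}

A \emph{continuous scheme} consists of a filtration $(\cF_t)_{t\in[0,1]}$ with the usual conditions, an $(\cF_t)$-Brownian motion $B$, an $\cF_0$-measurable $h\sim\mu$, and an $\cF_1$-measurable $\sigma\in[-1,1]$. Put
\[
M_t=\E[\sigma|\cF_t],\qquad\Gamma(t)=\E M_t^2,\qquad\cE=\E[\sigma(h+W_1)].
\]
The scheme is \emph{feasible} if $\Gamma(t)\ge t$ for all $t$. The \emph{trivial} scheme $\sigma\equiv1$ has $\Gamma\equiv1$. \emph{Mixing} two schemes by an $\cF_0$-measurable coin averages both $\Gamma$ and $\cE$. \emph{Rounding at time $t$} replaces $\sigma$ by a sign with conditional mean $M_t$, drawn at time $t$ with fresh randomness. This makes $\Gamma=1$ on $[t,1]$, leaves $\Gamma$ unchanged before $t$, and changes $\cE$ by at most $C\sqrt{1-t}$.

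The next identity is a form of the Auffinger--Chen representation \cite{AC15}.

\begin{lemma}\label{lem:verify}
For a continuous scheme and a step function $\gamma$, let $X_t=h+W_t+\int_0^tw_\gamma M\de s$ and
\[
D=\E\big[|X_1|-\sigma X_1\big]+\frac12\int_0^1w_\gamma\,\E\big(M_t-\partial_x\Phi(t,X_t)\big)^2\de t\ \ge0.
\]
Then
\begin{equation}\label{eq:verify}
\Par(\gamma)-\cE=\frac12\int_0^1w_\gamma(t)(\Gamma(t)-t)\de t+D.
\end{equation}
If $\partial_{xx}\Phi(t,\cdot)\le K$ for some $t$, then $\E(M_t-\partial_x\Phi(t,X_t))^2\le2KD$.
\end{lemma}

\begin{proof}
For bounded $\cF_t$-measurable $y$, It\^o's formula and \eqref{eq:pde} give
\[
\E\Phi(t,X_t+y)=\E|X_1+y|+\frac12\int_t^1w_\gamma\,\E\big[(M_s-\partial_x\Phi(s,X_s+y))^2-M_s^2\big]\de s.
\]
Take $t=y=0$ and use $\E[\sigma X_1]=\cE+\int w_\gamma\Gamma$ to get \eqref{eq:verify}. For general $t$, subtract the case $y=0$ and use $|X_1+y|\ge\sigma(X_1+y)$. This gives
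\[
\E[yM_t]-D\le\E[\Phi(t,X_t+y)-\Phi(t,X_t)]\le\E[y\,\partial_x\Phi(t,X_t)+Ky^2/2].
\]
Choose $y=(M_t-\partial_x\Phi(t,X_t))/K$.
\end{proof}

Martingale descriptions of $\ALG$ appear in \cite{AMS21,Mou25}; see also the un-inverted Parisi formula of \cite{Mou23}. We include a proof of the version we need.

\begin{proposition}\label{prop:dual}
$\ALG$ is the supremum of $\cE$ over feasible continuous schemes.
\end{proposition}

\begin{proof}
Feasible schemes have $\cE\le\ALG$ by \eqref{eq:verify}. For the converse, cut $[0,1]$ into $m$ equal intervals $I_l$ and impose only $\int_{I_l}\xi''(t)(\Gamma(t)-t)\de t\ge0$ for each $l$. By mixing, the possible joint values of $\cE$ and these $m$ integrals form a convex set. The trivial scheme satisfies all constraints strictly. By Lagrange duality there is a step function $\gamma\ge0$ such that the constrained supremum of $\cE$ equals the unconstrained supremum of $\cE+\frac12\int w_\gamma(\Gamma-t)$. The latter is $\Par(\gamma)$, because the Parisi SDE with $Y_0=h$ and $\sigma=\lim_{t\to1}m_t$ has $D=0$.

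Since $\Gamma$ is non-decreasing, we obtain a scheme with $\cE\ge\ALG-1/m$ and $\Gamma(t)\ge t-2/m$. Mix in the trivial scheme with weight $m^{-1/2}$ and round at time $1-2m^{-1/2}$. The result is feasible, and the loss vanishes as $m\to\infty$.
\end{proof}

\begin{remark}\label{rem:embed}
Each $k$-step scheme yields a continuous scheme of the same value with $\Gamma(q_{j-1})\ge q_j$ for $1\le j\le k+1$. Such a scheme is feasible, so $\ALG_k\le\ALG$. To construct it, round $\sigma$ to a sign at step $k$, set $W_{q_j}-W_{q_{j-1}}=a_jG_j$ for $j\le k$, and fill in $W$ with independent bridges and increments. Reveal $\cF_j$ at time $q_j$. Conversely, suppose a continuous scheme has $\Gamma(q_{j-1})\ge q_j$ along some $0=q_0<\dots<q_k=1$. The normalized increments of $W$ then define a $k$-step scheme of value $\cE$.
\end{remark}

\subsection{Gaussian Conditioning for Gradient Queries}\label{sec:cond}

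Conditioning on earlier gradients is the method of \cite{Bol14,BM11}. For matrices, Reeves \cite{Ree25} pads the answers with fresh noise to make them exactly Gaussian, and \cite{HCKO26} use this padding as an algorithm. We need a version for mixed tensors.

From now on points are rescaled to the unit ball. Define the sequences of symmetric tensors
\[
\phi(\bx)=(c_p\bx^{\otimes p})_{p\ge2},\qquad\psi(\bx)=(\sqrt p\,c_p\bx^{\otimes(p-1)})_{p\ge2},\qquad
\sS(\tau,\bv)=(\sqrt p\,\mathrm{Sym}(\tau_p\otimes\bv))_{p\ge2},
\]
where $\tau=(\tau_p)$ lies in the span of the $\psi(\bx)$. The maps $\phi,\psi$ take values in Hilbert spaces and have bounded first and second derivatives on the unit ball. There is an isonormal Gaussian process $\sG$ with
\[
\wt H_N(\sqrt N\bx)=\sqrt N\,\sG(\phi(\bx)),\qquad\nabla\wt H_N(\sqrt N\bx)\cdot\bv=\sG(\sS(\psi(\bx),\bv)).
\]
We have $\langle\psi(\bx),\psi(\by)\rangle=\xi'(\bx\cdot\by)$. Differentiating $\langle\phi(\bx),\phi(\by)\rangle=\xi(\bx\cdot\by)$ gives
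\begin{equation}\label{eq:kernel}
\begin{aligned}
\langle\sS(\psi(\bx),\bv),\phi(\by)\rangle&=\xi'(\bx\cdot\by)\,\bv\cdot\by,\\
\langle\sS(\psi(\bx),\bv),\sS(\psi(\by),\bu)\rangle&=\xi'(\bx\cdot\by)\,\bv\cdot\bu+\xi''(\bx\cdot\by)(\bv\cdot\by)(\bu\cdot\bx).
\end{aligned}
\end{equation}
We will use the following standard fact. Suppose $\sG$ is revealed on finite-dimensional subspaces, each chosen using earlier observations and independent randomness. Then, conditionally on all of this, $\sG$ is still isonormal on their orthogonal complement.

Let $\bx^1,\bx^2,\dots$ be adaptive queries. Let $P_j$ project onto $V_j=\mathrm{span}(\bx^1,\dots,\bx^j)$, and put $P_j^\perp=I-P_j$. Let $\psi_1,\psi_2,\dots$ be the Gram--Schmidt orthonormalization of $\psi(\bx^1),\psi(\bx^2),\dots$, with $\psi_j=0$ at a degenerate step. The first $j$ values and gradients reveal $\sG$ on
\[
L_j=\mathrm{span}\{\phi(\bx^l),\ \sS(\psi(\bx^l),\bv):l\le j,\ \bv\in\R^N\}.
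\]
Put $T_j=\{\sS(\psi_j,\bv):\bv\perp V_j\}$ and $T_j'=L_j\ominus(L_{j-1}+T_j)$. With fresh standard Gaussian vectors $\bom^j$, define $\bg^j$ by
\[
\bg^j\cdot\bv=\sG(\sS(\psi_j,P_j^\perp\bv))+\bom^j\cdot P_j\bv,
\]
or by $\bg^j=\bom^j$ if $\psi_j=0$. Let $\mathcal H_j$ be generated by the seed, the first $j$ answers and $\bom^1,\dots,\bom^j$.

\begin{lemma}\label{lem:cond}
We have $T_j\perp L_{j-1}$, and $\bg^j$ is a standard Gaussian vector independent of $\mathcal H_{j-1}$. For $|\bz|\le1$ put $A_j(\bz)=\langle\psi(\bz),\psi_j\rangle$. Then
\[
\sG(\Pi_{T_j}\phi(\bz))=A_j(\bz)\,\bg^j\cdot P_j^\perp\bz,\qquad
\Pi_{T_j'}\phi(\bz)=\Pi_{T_j'}\phi(P_j\bz),\qquad
\sum_{l\le j}A_l(\bz)^2\le\xi'(|P_j\bz|^2).
\]
\end{lemma}

\begin{proof}
If $\by\in V_j$ and $\bv\perp V_j$, the terms containing $\bv\cdot\by$ in \eqref{eq:kernel} vanish. By linearity, $T_j\perp L_{j-1}$, and $\bv\mapsto\sS(\psi_j,\bv)$ is an isometry on $V_j^\perp$ when $\psi_j\ne0$. This gives the law of $\bg^j$. The first formula follows from $\langle\phi(\bz),\sS(\psi_j,\bv)\rangle=A_j(\bz)\,\bz\cdot\bv$.

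By \eqref{eq:kernel} again, $\phi(\bz)-\phi(P_j\bz)-\sum_{l\le j}A_l(\bz)\sS(\psi_l,P_j^\perp\bz)$ is orthogonal to each generator of $L_j$. The sum lies in $L_{j-1}+T_j$, which proves the second formula. The third is Bessel's inequality, since $A_l(\bz)=A_l(P_j\bz)$ for $l\le j$.
\end{proof}

\section{The Main Algorithm}\label{sec:algo}

Here we prove Theorem~\ref{thm:main} and \eqref{eq:attain}. The proofs of Lemmas~\ref{lem:lp}, \ref{lem:gs} and \ref{lem:b} are postponed to Section~\ref{sec:proofs}.

\subsection{Choosing the Scheme}

The \emph{uniform grid} is $q_j=j\delta$ with $\delta=1/(k+1)$. The next lemma discretizes any feasible scheme and needs no regularity.

\begin{lemma}\label{lem:disc}
For every feasible continuous scheme there is a $k$-step scheme on the uniform grid with $|b_j|\le\sqrt\delta$ for all $j$ and value at least $\cE-\delta\sqrt{\xi''(1)}$. In particular $\ALG-\ALG_k\le\sqrt{\xi''(1)}/(k+1)$.
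\end{lemma}

\begin{proof}
Let $e\in L^2[0,1]$ represent the functional $f\mapsto\E[\sigma\int f\de B]$ on deterministic $f$. Then $\cE=\E[h\sigma]+\int\sqrt{\xi''}e$. Since $\int_r^se^2=\E[(M_s-M_r)\int_r^se\de B]$, Cauchy--Schwarz gives $\int_r^se^2\le\Gamma(s)-\Gamma(r)$. Define
\[
T(s)=\max_{0\le r\le s}\Big(r+\int_r^se^2\Big).
\]
Feasibility gives $s\le T(s)\le\Gamma(s)$, so $T(1)=1$; also $T(0)=0$. The function $T$ is absolutely continuous with $T'\ge e^2$, and $T'=e^2$ on the open set $\{T(s)>s\}$. On a component $I$ of this set, $T$ fixes both endpoints. Using $|e|\le(1+e^2)/2$ and the monotonicity of $\xi''$,
\[
\int_I\sqrt{\xi''}\,|e|\le\frac12\int_I\sqrt{\xi''}+\frac12\int_I\sqrt{\xi''(T)}\,T'=\int_I\sqrt{\xi''(T)}\,T'=\int_I\sqrt{\xi''(T)T'}\,|e|.
\]
Elsewhere $T(s)=s$ and $T'=1$ almost everywhere, so the first and last integrands agree.

Choose $0=s_0<\dots<s_{k+1}=1$ with $T(s_j)=q_j$. For $0\le j\le k$ put $b_j=(\int_{s_j}^{s_{j+1}}e^2)^{1/2}\le\sqrt\delta$. Cauchy--Schwarz on each interval now gives $\cE\le\E[h\sigma]+\sum_{j=0}^ka_{j+1}b_j$.

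Take $\cF_{s_{j+1}}$ as the $j$-th $\sigma$-field and $G_j=b_j^{-1}\int_{s_j}^{s_{j+1}}e\de B$. If $b_j=0$, use the normalized increment of $B$ instead. Then $\E[\sigma G_j]=b_j$ and $\Gamma_{j-1}=\Gamma(s_j)\ge q_j$. With $a_0=0$ the $a_j$ are non-decreasing, so the loss is at most
\[
\sum_{j=0}^k(a_{j+1}-a_j)b_j\le\sqrt\delta\,a_{k+1}\le\delta\sqrt{\xi''(1)}.\qedhere
\]
\end{proof}

A scheme that is almost as good can be found by linear programming.

\begin{lemma}\label{lem:lp}
In $O(N\log(k\Lambda))+\mathrm{poly}(k,\Lambda,\log N)$ operations one can compute a $k$-step scheme on the uniform grid with $\sigma=\pm1$, $|b_j|\le2\sqrt\delta$, and value at least $\ALG-\sqrt{\xi''(1)}/k$. It is a Markov chain on $\mathrm{poly}(k,\Lambda)$ states driven by the $G_j$, and $M_j$ is a tabulated function of the state at step $j$.
\end{lemma}

\subsection{The Iteration}

Fix a $k$-step scheme with $\sigma=\pm1$ and all $\delta_j=q_j-q_{j-1}$ positive. Draw independent uniform signs $\epsilon_i$ and replace $H_N(\bx)$ by $H_N(\epsilon_1x_1,\dots,\epsilon_Nx_N)$; this is undone at the end. The field becomes $(\epsilon_ih_i)$. The random part keeps its law and is independent of the signs.

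Site $i$ simulates its own copy $(M_{j,i})_{0\le j\le k}$ of the scheme, conditioned on $h=h_i$. At step $j$ it receives the input $G_j=\epsilon_ig^j_i$ and draws its next state from the appropriate conditional law.

The queries are built from a delayed martingale which satisfies \eqref{eq:lag} with equality. The delay also removes the need for the separate root-finding phase of \cite{Sel24}. Put $M_{-1}=0$ and $\Gamma_{-1}=0$, and interpolate $j\mapsto\Gamma_j$ linearly. For $1\le j\le k$ let $\theta_j\le j-1$ be the first point where the interpolation equals $q_j$, and let $\theta_{k+1}=k$. With independent uniform $U_i\in[0,1)$, set
\[
\bm^0=0,\qquad m_i^j=\epsilon_iM_{\lfloor\theta_j+U_i\rfloor,i}/\sqrt N,\qquad1\le j\le k+1.
\]
Thus $\bm^j$ is known after $j-1$ steps. Starting from $\bx^0=0$, where $\nabla\wt H_N$ vanishes, iterate
\begin{equation}\label{eq:iter}
\begin{aligned}
\be^j&=P_{j-1}^\perp\bm^j/|P_{j-1}^\perp\bm^j|,\qquad\bx^j=\bx^{j-1}+\sqrt{\delta_j}\,\be^j,\\
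\bg^j&=a_j^{-1}P_j^\perp\big(\nabla\wt H_N(\sqrt N\bx^j)-\nabla\wt H_N(\sqrt N\bx^{j-1})\big)+P_j\bom^j
\end{aligned}
\end{equation}
for $1\le j\le k$. If $P_{j-1}^\perp\bm^j=0$, a fixed rule selects a unit vector $\be^j\perp V_{j-1}$. The output is $\bsig=\sqrt N\bz\in\Sigma_N$, where $\bz=\bm^{k+1}$. For the analysis we also apply the first line of \eqref{eq:iter} with $j=k+1$, and write $\by=\bx^{k+1}$.

By construction $\bx^j\cdot\bx^l=q_{\min(j,l)}$ exactly. Hence $\psi_j=(\psi(\bx^j)-\psi(\bx^{j-1}))/a_j$ and $A_j(\by)=a_j$. In particular the $\bg^j$ in \eqref{eq:iter} are those of Lemma~\ref{lem:cond}, so \emph{the $N$ simulations are exactly independent and have the correct laws}. The random signs make $(\epsilon_iM_{j,i})_{j\ge-1}$ a martingale in its own filtration. So the sequences $(m_i^j)_{j\ge0}$ are independent martingales, and $\E|\bm^j|^2=q_j$.

Call a random variable \emph{negligible} if it can be written as $Z+Z'$ with
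\[
\E Z=0,\qquad\E Z^2\le C\log^2(2k)/N,\qquad\E|Z'|\le Ck/N.
\]

\begin{lemma}\label{lem:gs}
We have $\E|\bz-\by|^2\le11(k+1)/N$. On the uniform grid, $\sum_j\lambda_j\be^j\cdot(\bz-\by)$ is negligible for any deterministic $\lambda_j$ with $|\lambda_j|\le\sqrt\delta$.
\end{lemma}

\begin{lemma}\label{lem:b}
Let $\hat b_j=\bg^j\cdot P_j^\perp\bz/\sqrt N$, and regard $a,b,\hat b$ as vectors in $\R^k$. Then $\E|\hat b-b|^2\le Ck/N$, and $a\cdot(\hat b-b)$ is negligible.
\end{lemma}

\subsection{The Energy of the Output}

Let $\hat a_j=A_j(\bz)$. By Lemma~\ref{lem:cond},
\begin{equation}\label{eq:energy}
\frac{H_N(\bsig)}N=\frac1N\sum_ih_iM_{k,i}+\hat a\cdot\hat b+\frac R{\sqrt N},\qquad R=\sG\big(\Pi_{(T_1+\dots+T_k)^\perp}\phi(\bz)\big).
\end{equation}
The first term has mean $\E[h\sigma]$ and variance at most $\Lambda^2/N$. The queries and the output depend on $\sG$ only through its values on $T_1,\dots,T_k$. So $R$ is conditionally a centered Gaussian of variance at most $\xi(1)$. Bessel's inequality gives $|b|\le1$, $|\hat a|\le C$ and $|\hat a-a|\le\|\psi(\bz)-\psi(\by)\|\le C|\bz-\by|$.

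\begin{proof}[Proof of \eqref{eq:attain}]
Take a nearly optimal scheme and round $\sigma$ to a sign. Mix in $\sigma\equiv1$ with a small weight $\lambda$, and replace $q_j$ by $(1-\lambda)q_j+\lambda j/(k+1)$. This gives a strictly increasing grid and a value within $N^{-1/2}$ of $\ALG_k$. By Lemmas~\ref{lem:gs} and \ref{lem:b}, the difference $\hat a\cdot\hat b-a\cdot b=\hat a\cdot(\hat b-b)+(\hat a-a)\cdot b$ has $L^1$ norm at most $C\sqrt{k/N}$. Now use \eqref{eq:energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use the scheme of Lemma~\ref{lem:lp}. The projections cost $O(Nk^2)$ operations and the table look-ups cost $O(Nk\log(k\Lambda))$. By \eqref{eq:energy}, both \eqref{eq:mean} and \eqref{eq:fluct} follow once we show that
\[
\hat a\cdot\hat b-a\cdot b=a\cdot(\hat b-b)+(\hat a-a)\cdot(\hat b-b)+(\hat a-a)\cdot b
\]
is negligible. The first term is covered by Lemma~\ref{lem:b}. The second has $L^1$ norm at most $Ck/N$ by Cauchy--Schwarz.

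The third term is $F(\bz)-F(\by)$, where $F(\bx)=\langle\psi(\bx),\sum_jb_j\psi_j\rangle$. The Hessian of $F$ is bounded by $C$, so this equals $\nabla F(\by)\cdot(\bz-\by)+O(|\bz-\by|^2)$. The formula for $\psi_j$ gives $\nabla F(\by)=\sum_{l\le k}\lambda_l\be^l$ with the deterministic coefficients
\[
\lambda_l=\sqrt\delta\Big(\frac{b_l}{a_l}\xi''(q_l)+\sum_{l<j\le k}\frac{b_j}{a_j}\big(\xi''(q_j)-\xi''(q_{j-1})\big)\Big).
\]
Now $a_j^2\ge\frac\delta2\xi''(q_j/2)\ge c\delta\xi''(q_j)$, so $|b_j|/a_j\le C/\sqrt{\xi''(q_j)}$. The $j$-th summand is therefore at most $2C(\sqrt{\xi''(q_j)}-\sqrt{\xi''(q_{j-1})})$ in absolute value. Summing gives $|\lambda_l|\le C\sqrt\delta$, and Lemma~\ref{lem:gs} finishes the proof.
\end{proof}

\section{Impossibility of Exceeding $\ALG_k$ in $k$ Rounds}

We now prove \eqref{eq:upper}. Orthogonalization has been used to bound first order methods in estimation problems \cite{MW22}. Our algorithms need not obey any state evolution. We instead condition on $2n$ scalar statistics and extract a scheme from the conditioned law.

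Use the notation of Subsection~\ref{sec:cond}. Let $n_r$ be the number of queries in the first $r$ rounds, and let $\be^1,\dots,\be^n$ be the Gram--Schmidt vectors of the queries, with $\be^j=0$ at a degenerate step. Put $\bz=\bsig/\sqrt N$, $\hat a_j=A_j(\bz)$ and $\hat\alpha_j=\bz\cdot\be^j$. For $\alpha\in\R^n$ let $\by^j(\alpha)=\sum_{l\le j}\alpha_l\be^l$, so that $P_j\bz=\by^j(\hat\alpha)$. Write $\eta=n/N$.

\paragraph{Linearizing the energy.}
Let $\Xi=\bh\cdot\bsig/N+\sum_j\hat a_j\bg^j\cdot\bz/\sqrt N$. By Lemma~\ref{lem:cond},
\begin{gather*}
\sqrt N\big(H_N(\bsig)/N-\Xi\big)=\sG(\Pi_{L_n^\perp}\phi(\bz))+Z_1(\hat\alpha)-Z_2(\hat a,\hat\alpha),\\
Z_1(\alpha)=\sum_j\sG\big(\Pi_{T_j'}\phi(\by^j(\alpha))\big),\qquad Z_2(a,\alpha)=\sum_ja_j\bg^j\cdot\by^j(\alpha).
\end{gather*}
The first term on the right has second moment at most $\xi(1)$. For deterministic $|\alpha|\le1$ and $|a|^2\le\xi'(1)$, both sums are $(\mathcal H_j)$-martingales with conditionally Gaussian increments. The $T_j'$ are orthogonal, and by Lemma~\ref{lem:cond} we may replace $\by^j$ by $\by^n$ in $Z_1$. So the conditional variances of $Z_1(\alpha)-Z_1(\alpha')$ sum to at most $\|\phi(\by^n(\alpha))-\phi(\by^n(\alpha'))\|^2\le C|\alpha-\alpha'|^2$. For $Z_2$ the corresponding bound is $C(|a-a'|^2+|\alpha-\alpha'|^2)$. Both processes thus have sub-Gaussian increments, and Dudley's inequality gives $\E\sup|Z_1|+\E\sup|Z_2|\le C\sqrt n$. Hence
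\begin{equation}\label{eq:lin}
\E|H_N(\bsig)/N-\Xi|\le C\sqrt\eta.
\end{equation}

\paragraph{Extracting a scheme.}
Partition the range of $(\hat a,\hat\alpha)$ into at most $(C/\eta)^{2n}$ cells of diameter at most $\eta$. Let $E$ be the event that $(\hat a,\hat\alpha)$ lies in a given cell and $\Xi>\ALG_k$. Suppose $p=\mathbb P(E)>0$, let $\Q=\mathbb P(\cdot|E)$, and fix a value $(\bar a,\bar\alpha)$ taken on $E$. Write
\[
\sum_{n_{r-1}<j\le n_r}\bar a_j\bg^j=a_r'\,\wt\bg^r,\qquad a_r'=\Big(\sum_{n_{r-1}<j\le n_r}\bar a_j^2\Big)^{1/2},
\]
taking $\wt\bg^r=\bg^{n_r}$ if $a_r'=0$. Under $\mathbb P$, $\wt\bg^r$ is standard Gaussian and independent of $\mathcal H_{n_{r-1}}$.

Work under $\Q$ with an independent uniform index $I\in[N]$. Let $\cF_r$ be generated by $\mathcal H_{n_r}$ and $I$, and set $h=h_I$, $\sigma=\sigma_I$. The law of $\wt g^r_I$ given $\cF_{r-1}$ has a density. Let $G_r$ be the image of $\wt g_I^r$ under the monotone map which sends this law to $\mathsf N(0,1)$. Then $G_r$ is standard Gaussian, $\cF_r$-measurable, and independent of $\cF_{r-1}$. Apply Talagrand's inequality $W_2(\cdot,\mathsf N(0,1))^2\le2\,\mathrm{KL}(\cdot\|\mathsf N(0,1))$ from \cite{Tal96}, then superadditivity of relative entropy over coordinates, then the chain rule. This gives
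\begin{equation}\label{eq:t2}
\sum_r\E^\Q(G_r-\wt g_I^r)^2\le\frac2N\mathrm{KL}(\Q\|\mathbb P)=\frac2N\log\frac1p.
\end{equation}

The vector $\bu=\by^{n_r}(\bar\alpha)$ is known before round $r$ is answered. Since $\Gamma_{r-1}=\E^\Q|\E^\Q[\bz|\mathcal H_{n_{r-1}}]|^2$,
\[
\Gamma_{r-1}\ge\E^\Q[2\bz\cdot\bu-|\bu|^2]=\E^\Q\big[|P_{n_r}\bz|^2-|P_{n_r}\bz-\bu|^2\big]\ge\sum_{l\le n_r}\bar\alpha_l^2-3\eta.
\]
The last formula of Lemma~\ref{lem:cond} now yields $\sum_{s\le r}(a_s')^2\le\xi'(\Gamma_{r-1})+3\xi''(1)\eta$. Define the grid by $\xi'(q_r)=(\sum_{s\le r}(a_s')^2-3\xi''(1)\eta)_+$. Then \eqref{eq:lag} holds, so we have a $k$-step scheme. Its weights satisfy $0\le a_r\le a_r'$, and so $|a-a'|^2\le|a'|^2-|a|^2\le C\eta$.

The value of this scheme is at most $\ALG_k$. With \eqref{eq:t2} we get
\[
\E^\Q\Xi\le\ALG_k+C\sqrt\eta+C\sqrt{\frac{\log(1/p)}N}+\frac\eta{\sqrt N}\E^\Q\|(\bg^1,\dots,\bg^n)\|_{\rm op}.
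\]
Multiply by $p$ and sum over cells. Under $\mathbb P$ the operator norm has mean at most $2\sqrt N$. Jensen's inequality gives $\sum p\sqrt{\log(1/p)}\le C\sqrt{n\log(e/\eta)}$. Hence $\E(\Xi-\ALG_k)_+\le C\sqrt{\eta\log(e/\eta)}$. Together with \eqref{eq:lin}, this completes the proof of Theorem~\ref{thm:exact}.\qed

\section{Proof of Theorem~\ref{thm:sharp}}

In this section constants may also depend on $\mu$ and on fixed time intervals. By $L^1$ approximation we may assume that the $\gamma_m$ are step functions. Put $w_m=\xi''\gamma_m$ and $\nu_m=w_m\de t$. Applying \eqref{eq:verify} to the trivial scheme shows that $\int(1-t)\de\nu_m$ is bounded. So a vague limit exists, and we assume $\nu_m\to\nu$ on $[0,1)$.

Letting $m\to\infty$ in \eqref{eq:verify} gives two inequalities:
\begin{align}
\cE&\le\ALG-\frac12\int(\Gamma(t-)-t)\de\nu&&\text{for feasible schemes},\label{eq:d1}\\
\cE&\le\ALG+\frac12\int f\de\nu&&\text{if }f\in C_c((0,1))\text{ and }\Gamma(t)\ge t-f(t).\label{eq:d2}
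\end{align}
In \eqref{eq:d1} we set $\Gamma(0-)=\Gamma(0)$ and use that the integrand is non-negative and lower semicontinuous.

We also need time changes. Extend a scheme past time $1$ by independent Brownian increments. Let $\theta:[0,1]\to[0,\infty)$ be smooth with $\theta'>0$ and $\theta(1)\ge1$. Keep $h$ and $\sigma$, but use the filtration $\cF_{\theta(t)}$ and the Brownian motion $\int_{\theta(0)}^{\theta(t)}\sqrt{(\theta^{-1})'}\de B$. The new scheme has
\begin{equation}\label{eq:time}
\Gamma^\theta=\Gamma\circ\theta,\qquad\cE^\theta=\E[h\sigma]+\E\Big[\sigma\int_0^1\chi_\theta\de B\Big],\qquad\chi_\theta=\sqrt{(\xi'\circ\theta^{-1})'}\,\mathbf 1_{[\theta(0),1]}.
\end{equation}
The last expectation is a linear functional of $\chi_\theta\in L^2[0,1]$ with norm at most $1$.

\subsection{Regularity of Nearly Optimal Schemes}

The following estimate is proved by Bernstein's method.

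\begin{lemma}\label{lem:bern}
Let $\gamma$ be a step function, $t<s<1$, and $\tau=\xi'(s)-\xi'(t)$. If $\int_t^sw_\gamma\le\sqrt\tau/4$, then $\partial_{xx}\Phi_\gamma(t,\cdot)\le\sqrt{2/\tau}$.
\end{lemma}

\begin{proof}
Run the Parisi SDE on $[t,s]$ from an arbitrary point. Put
\[
\vartheta(r)=\xi'(s)-\xi'(r)-2\sqrt\tau\int_r^sw_\gamma\le\tau,\qquad Z_r=m_r^2+\vartheta(r)u_r^2-1.
\]
By \eqref{eq:ito} the drift of $Z$ is $2w_\gamma u^2(\sqrt\tau-\vartheta u)+\vartheta\xi''v^2$. When $Z>0$ we have $\vartheta>0$, and $\vartheta u\le\sqrt\tau\sqrt{\vartheta u^2}\le\sqrt\tau(1+Z)$. On this event the drift is at least $-C_\gamma Z$, because $w_\gamma$ and $u$ are bounded. Since $Z_s\le0$, Tanaka's formula gives $\E(Z_r)_+\le C_\gamma\int_r^s\E(Z_{r'})_+\de r'$. By Gr\"onwall's inequality $Z_t\le0$. Finally $\vartheta(t)\ge\tau/2$.
\end{proof}

Call $J=[t_0,t_1]\subset(0,1)$ a \emph{window} if $\nu([t_0,s])<\frac14\sqrt{\xi'(s)-\xi'(t_1)}$ for some $s\in(t_1,1)$. By Lemma~\ref{lem:bern}, on each window $\partial_{xx}\Phi_{\gamma_m}\le K$ for all large $m$, with $K$ independent of $m$. Subintervals of windows are windows. Lebesgue-almost every $t$ is interior to a window, since $\nu([t-r,t+r])=O(r)$ for almost every $t$.

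Now fix any feasible schemes, indexed by $m$, with $\cE_m\to\ALG$. Denote their second moment functions by $\Gamma_m(\cdot)$. After passing to a subsequence, these converge at continuity points to a right-continuous non-decreasing $\Gamma_*$ with $\Gamma_*(t)\ge t$.

\begin{lemma}\label{lem:window}
Let $J=[t_0,t_1]$ be a window.
\begin{enumerate}
\item[(a)] $\Gamma_*$ is Lipschitz on $(t_0,t_1)$, and $\mathrm d\Gamma_m\to\Gamma_*'\de t$ in total variation on $(t_0,t_1]$.
\item[(b)] If $\nu(J)=0$, then $\Gamma_*$ is convex on $(t_0,t_1)$.
\item[(c)] If $\Gamma_*(t)=t$ on $J$, then $w>0$ almost everywhere on $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:verify} to the $m$-th scheme and $\gamma_m$. By feasibility, $D\le\Par(\gamma_m)-\cE_m\to0$. Let $Y$ solve the Parisi SDE on $J$ with $Y_{t_0}=X_{t_0}$ and the same $W$. Gr\"onwall's inequality gives
\[
|X_{t_1}-Y_{t_1}|\le e^{K\nu_m(J)}\int_J|M_t-\partial_x\Phi(t,X_t)|\de\nu_m,
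\]
and the right side has $L^2$ norm at most $C\sqrt D$. Put $\wt M_t=\partial_x\Phi(t,Y_t)$. The last part of Lemma~\ref{lem:verify} then gives $\E(M_{t_1}-\wt M_{t_1})^2\le CD$.

Both $M$ and $\wt M$ are martingales bounded by $1$. Over any interval, the increment of $\Gamma_m-\E\wt M^2$ is the inner product of the increments of $M-\wt M$ and $M+\wt M$. By Cauchy--Schwarz, its total variation on $J$ is at most $C\sqrt D$.

Let $f_m(t)=\E u_t^2\le K^2$ and $g_m(t)=\E v_t^2$, computed along $Y$. By \eqref{eq:ito},
\begin{equation}\label{eq:fg}
(\E\wt M^2)'=\xi''f_m,\qquad f_m'\ge\xi''g_m-2K^3w_m,\qquad g_m'\ge-6Kw_mg_m.
\end{equation}
Thus the $f_m$ have uniformly bounded variation and are precompact in $L^1(J)$. Any limit $f$ satisfies $\Gamma_*'=\xi''f$, so the limit is unique. This proves (a). If $\nu(J)=0$, then $f$ is non-decreasing, as is $\xi''$. This proves (b).

In case (c), $f=1/\xi''$ is non-increasing. Pass to a subsequence along which $f_m\to f$ almost everywhere. Then for almost all $r<r'$ in $J$,
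\begin{equation}\label{eq:gnu}
\limsup_m\int_r^{r'}\xi''g_m\le2K^3\nu([r,r']).
\end{equation}

We claim that $\liminf_m\int_{t_0}^rg_m>0$ for each $r\in(t_0,t_1)$. Otherwise the martingale part of $u$ on $[t_0,r]$ tends to $0$ in $L^2$ along a subsequence. Let $\bar u$ solve $\bar u'=-w_m\bar u^2$ with $\bar u_{t_0}=u_{t_0}$. It is $\cF_{t_0}$-measurable and lies in $[0,K]$. The inequalities of Doob and Gr\"onwall give $\E\sup_{[t_0,r]}|u-\bar u|^2\to0$. So $\int_{t_0}^r\bar u\de W$ differs by $o(1)$ in $L^2$ from $\wt M_r-\wt M_{t_0}\in[-2,2]$. But this integral is a centered Gaussian given $\cF_{t_0}$. Its conditional variance, which is bounded, must therefore tend to $0$ in probability. This forces $\int_{t_0}^r\Gamma_*'=0$, a contradiction.

By the claim and the last inequality in \eqref{eq:fg}, $g_m\ge c_r>0$ on $[r,t_1]$ for all large $m$. Then \eqref{eq:gnu} bounds $w$ below by a positive constant almost everywhere on $[r,t_1]$. Since $r>t_0$ is arbitrary, (c) follows.
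\end{proof}

The use of convexity on gaps in the next proof follows the full support arguments of \cite{AMS21,Sel24}, which assume that a minimizer exists.

\begin{proposition}\label{prop:contact}
We have $\nu\ne0$. With $q=\min\operatorname{supp}\nu$, we have $\Gamma_*(t)=t$ on $(q,1)$ and $w>0$ almost everywhere on $(q,1)$.
\end{proposition}

\begin{proof}
Suppose $\nu=0$. The scheme $\sigma=\operatorname{sign}(h+W_1)$ has $\cE=\Par(0)$. Round it at time $1-\eps$ and apply \eqref{eq:verify}. This gives $\Par(\gamma_m)\ge\Par(0)-C\sqrt\eps-\nu_m([0,1-\eps])$, so $\ALG=\Par(0)$. Now apply Lemma~\ref{lem:verify} with $\gamma=0$ to our feasible schemes. It gives $t\le\E[\partial_x\Phi_0(t,h+W_t)^2]$ for all $t<1$. However, $1-\partial_x\Phi_0(t,x)^2\ge c$ for $|x|\le\sqrt{1-t}$, and the density of $h+W_t$ is bounded below on $[-1,1]$ for $t\ge1/2$. So $1-t\ge c\sqrt{1-t}$, which is false near $1$.

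Next apply \eqref{eq:d1} after the time change $\theta(t)=t+\lambda$. By \eqref{eq:time},
\[
\frac12\int\big(\Gamma_m((t+\lambda)-)-t\big)\de\nu\le\ALG-\cE_m+\|\chi_\theta-\sqrt{\xi''}\|_{L^2}.
\]
We have $\liminf_m\Gamma_m((t+\lambda)-)\ge\Gamma_*(t)$. Use Fatou's lemma and then let $\lambda\to0$. It follows that $\nu$ is carried by $\mathcal Z=\{t:\Gamma_*(t)=t\}$.

Suppose $\Gamma_*(t')>t'$ for some $t'\in(q,1)$. Let $l=\sup(\mathcal Z\cap[0,t'])$ and $r=\inf((\mathcal Z\cap[t',1))\cup\{1\})$. Then $\nu((l,r))=0$, and monotonicity gives $r>t'$ and $\Gamma_*(r-)\le r$. If $l\notin\mathcal Z$, then $l>0$ and $\nu([l,r))=0$, so $l$ is interior to a window. Then $\Gamma_*$ is continuous at $l$, which gives $l\in\mathcal Z$ after all. Thus $\Gamma_*(l)=l$ and $l<t'$. Every point of $(l,r)$ is interior to a window of zero mass, so $\Gamma_*$ is convex on $(l,r)$ by Lemma~\ref{lem:window}(b). Hence $\Gamma_*(t')\le t'$, a contradiction. The last assertion follows from Lemma~\ref{lem:window}(c).
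\end{proof}

In particular $\kappa>0$. The number $q$ does not depend on the subsequence. So for any feasible schemes with $\cE_m\to\ALG$, the total variation of $\Gamma_m(t)-t$ tends to $0$ on every window in $(q,1)$.

\subsection{The Lower Bound on the Gap}

For each $k$ choose a scheme of value $\cE_k\ge\ALG_k-k^{-2}$, and embed it in continuous time by Remark~\ref{rem:embed}. Call its second moment function $\Gamma^{(k)}$. By Lemma~\ref{lem:disc}, $\cE_k\to\ALG$.

Let $U$ be a finite union of non-overlapping windows in $(q,1)$. The grid points cut $U$ into at most $k+C_U$ intervals $I=[l,r]$, and each satisfies $\Gamma^{(k)}(l)\ge r$. Fix $\eps>0$. Call $I$ \emph{good} if the total variation of $\Gamma^{(k)}(t)-t$ on $I$ is at most $\eps|I|$. By the previous subsection, the other intervals have total length $o(1)$. On a good interval, $\Gamma^{(k)}(t)-t\ge(1-\eps)|I|$. By \eqref{eq:d1} and two applications of Cauchy--Schwarz,
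\[
\frac{2(\ALG-\cE_k)}{1-\eps}\ge\sum_{I\text{ good}}|I|\int_Iw\ge\sum_{I\text{ good}}\Big(\int_I\sqrt w\Big)^2\ge\frac{\big(\int_U\sqrt w-o(1)\big)^2}{k+C_U}.
\]
Let $k\to\infty$ and $\eps\to0$, and let $U$ exhaust $(q,1)$ up to a null set. We obtain $\liminf_kk(\ALG-\ALG_k)\ge\kappa$. Lemma~\ref{lem:disc} now gives $\kappa\le\sqrt{\xi''(1)}$.

\subsection{The Upper Bound on the Gap}

First we show that for small $\beta>0$ there is a scheme with
\begin{equation}\label{eq:margin}
\Gamma(t)\ge\min(t+\beta,1),\qquad\cE\ge\ALG-C\beta.
\end{equation}
Take a feasible scheme within $\beta$ of optimal and apply $\theta(t)=t/(1-\beta)$. In $\chi_\theta$ this multiplies each $c_p$ by $(1-\beta)^{(p-1)/2}$. So $|\chi_\theta-\sqrt{\xi''}|\le C\beta$ by the triangle inequality in $\ell^2$. Mixing in the trivial scheme with weight $\beta$ gives \eqref{eq:margin}.

Fix $\eta>0$ and a non-negative $f\in C_c^\infty((0,1))$. For small $\lambda>0$, take the scheme \eqref{eq:margin} with $\beta=\eta\lambda$ and apply the two time changes $\theta_\pm(t)=t\pm\lambda f(t)$. Since $\xi''>0$ on the support of $f$, we have $\chi_{\theta_+}+\chi_{\theta_-}=2\sqrt{\xi''}+O_f(\lambda^2)$ uniformly. By \eqref{eq:d2}, $\cE^{\theta_-}\le\ALG+\frac\lambda2\int f\de\nu$. Therefore
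\[
\cE^{\theta_+}\ge2\cE-\cE^{\theta_-}-O_f(\lambda^2)\ge\ALG-\lambda\Big(\frac12\int f\de\nu+2C\eta\Big)-O_f(\lambda^2).
\]
Moreover $\Gamma^{\theta_+}(t)\ge\min(t+\lambda(f(t)+\eta),1)$. Iterating the right side from $t=0$ reaches $1$ after $(1+o(1))\lambda^{-1}\int_0^1(f+\eta)^{-1}$ steps. Use Remark~\ref{rem:embed} and the fact that $\ALG_k$ is non-decreasing in $k$. We obtain
\begin{equation}\label{eq:prod}
\limsup_kk(\ALG-\ALG_k)\le\Big(\frac12\int f\de\nu+2C\eta\Big)\int_0^1\frac{\mathrm dt}{f+\eta}.
\end{equation}

By density, \eqref{eq:prod} holds for every non-negative $f\in L^1((0,1),\nu+\mathrm dt)$. Take $f=0$ on a Lebesgue-null set carrying the singular part of $\nu$, and $f=\min(w^{-1/2},\eta^{-1})$ elsewhere. Then $\int f\de\nu\le\int\sqrt w$ and $\int(f+\eta)^{-1}\le\int\sqrt w+\eta$. As $\eta\to0$, the resulting bound tends to $\kappa$. This proves Theorem~\ref{thm:sharp}.\qed

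\section{Proof of Lemmas~\ref{lem:lp}, \ref{lem:gs} and \ref{lem:b}}\label{sec:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:lp}]
Let $\eta^{-1}=\lceil C_0\Lambda k^4\rceil$ for a large $C_0=C_0(\xi)$. Choose functions $\hat h$ of $h$ and $\hat G_j$ of $G_j$, each taking $\mathrm{poly}(1/\eta)$ rational values, with $\E|h-\hat h|\le2\eta$ and $\E|G_j-\hat G_j|\le\eta$. For $h$, truncate at $\Lambda^2/\eta$ and round to $\eta\mathbb Z$. For $G_j$, use cells of equal probability. All cell probabilities are then rational.

Let $\mathcal S=\eta\mathbb Z\cap[-1,1]$. The unknowns are a law for $(\hat h,S_0)$ and laws for $(S_{j-1},\hat G_j,S_j)$, $1\le j\le k$, where $S_j\in\mathcal S$ and $S_k=\pm1$. We require that the marginals be consistent, that $\hat h$ and $\hat G_j$ have their given laws, and that $\hat G_j$ be independent of $S_{j-1}$. We also require, for all $j$ and $s\in\mathcal S$,
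\[
\big|\E[(S_j-s)\mathbf 1_{S_{j-1}=s}]\big|\le\eta\,\mathbb P(S_{j-1}=s),\qquad\E S_{j-1}^2\ge q_j+2k\eta,\qquad|\E[S_j\hat G_j]|\le\beta.
\]
Here $\beta$ is a rational number in $[\frac54\sqrt\delta,\frac74\sqrt\delta]$. We maximize $\E[\hat hS_0]+\sum_ja_j\E[S_j\hat G_j]$, with the $a_j$ rounded to $\eta\mathbb Z$. Since the law of $\hat G_j$ is fixed, this is a linear program. Its bit size is $\mathrm{poly}(k,\Lambda,\log N)$, so it can be solved in the stated time.

To bound its optimum from below, take a scheme from Lemma~\ref{lem:disc} and Proposition~\ref{prop:dual} with value at least $\ALG-\delta\sqrt{\xi''(1)}-\eta$. It has $\sigma=\pm1$ by feasibility. Mix in $\sigma\equiv1$ with weight $(2k+1)\eta/\delta$, so that $\Gamma_{j-1}\ge q_j+(2k+1)\eta$. Let $S_j$ be a point of $\mathcal S$ nearest to $M_j$. All constraints then hold, and the objective is at least $\ALG-\delta\sqrt{\xi''(1)}-C\Lambda k^2\eta$.

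Conversely, a solution defines a Markov chain: draw $S_0$ given $\hat h$, and $S_j$ given $(S_{j-1},\hat G_j)$. By induction each triple has the prescribed law. Put $\sigma=S_k$. Then $M_j$ is a function of $S_j$, computable by backward recursion, and the first displayed constraint gives $|M_j-S_j|\le k\eta$. It follows that $\Gamma_{j-1}\ge q_j$ and $|b_j-\E[S_j\hat G_j]|\le(k+1)\eta$. So $|b_j|\le2\sqrt\delta$, and the value is within $C\Lambda k^2\eta$ of the objective. For large $C_0$, the errors add up to less than $\sqrt{\xi''(1)}(1/k-\delta)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gs}]
Use the filtration generated by $(\bm^j)$, to which $(\be^j)$ is adapted. Put
\[
\bD^j=\bm^j-\bm^{j-1},\qquad r_j=|P_{j-1}^\perp\bD^j|=\be^j\cdot\bm^j,\qquad\zeta_j=\be^j\cdot(\bz-\bm^j).
\]
Both $\bz$ and $\by$ lie in $V_{k+1}$, and $\be^j\cdot(\bz-\by)=r_j-\sqrt{\delta_j}+\zeta_j$. Given the first $j$ steps, the coordinates of $\bz-\bm^j$ are independent and centered, with variances at most $1/N$. So $\zeta_j$ is conditionally centered and $\E\zeta_j^2\le1/N$. Orthogonality of martingale increments gives
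\begin{equation}\label{eq:leak}
\sum_j\E|P_{j-1}\bD^j|^2=\sum_l\sum_{j>l}\E(\be^l\cdot\bD^j)^2=\sum_{l\le k}\E\zeta_l^2\le k/N.
\end{equation}
Next, $|\bD^j|^2$ has mean $\delta_j$ and variance at most $\sum_i\E(\Delta_i^j)^4\le4\delta_j/N$. Hence $\E(|\bD^j|-\sqrt{\delta_j})^2\le4/N$. Since $0\le|\bD^j|-r_j\le|P_{j-1}\bD^j|$, we get
\begin{equation}\label{eq:r}
\sum_j\E(r_j-\sqrt{\delta_j})^2\le10(k+1)/N.
\end{equation}
This proves the first claim.

For the second, write
\[
\sum_j\lambda_j\be^j\cdot(\bz-\by)=\sum_j\lambda_j\zeta_j+\sum_j\frac{\lambda_j}{2\sqrt\delta}(|\bD^j|^2-\delta)-\sum_j\frac{\lambda_j}{2\sqrt\delta}\big(|P_{j-1}\bD^j|^2+(r_j-\sqrt\delta)^2\big).
\]
The third sum has $L^1$ norm at most $Ck/N$ by \eqref{eq:leak} and \eqref{eq:r}. The first two are centered. By independence of the sites and Burkholder's inequality, the second has variance at most $\sum_i\E(\sum_j(\Delta_i^j)^2)^2\le C/N$.

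The first sum equals $\sum_{j\le k}\bD^{j+1}\cdot\bv^j$, where $\bv^j=\sum_{l\le j}\lambda_l\be^l$. Put $v^*_{j,i}=\max_{l\le j}(v_i^l)^2$ and $v^*_{0,i}=0$. Its variance is at most
\[
\sum_{i,j}\E\big[v^*_{j,i}(\Delta_i^{j+1})^2\big]=\sum_{i,l}\E\Big[(v^*_{l,i}-v^*_{l-1,i})\sum_{j\ge l}(\Delta_i^{j+1})^2\Big]\le\frac1N\E\sum_iv^*_{k,i}.
\]
The Rademacher--Menshov inequality, applied to the orthonormal system $(\be^l)$ in $\ell^2([N])$, gives $\sum_iv^*_{k,i}\le C\log^2(2k)\sum_l\lambda_l^2\le C\log^2(2k)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:b}]
Let $\E_j$ denote expectation given all the $\epsilon_i$, $U_i$ and the simulations through step $j$. Put $\bz^j=\E_j\bz$. Note that $\be^j$ and $P_j$ are known at step $j-1$. Write $\hat b_j-b_j=Z_j-D_j/\sqrt N$, where
\[
Z_j=\Big(\frac{\bg^j\cdot\bz}{\sqrt N}-b_j\Big)-\frac{\bg^j\cdot P_j\bz^{j-1}}{\sqrt N},\qquad D_j=\bg^j\cdot P_j(\bz-\bz^{j-1}).
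\]
For a deterministic $\lambda\in\R^k$, $\lambda\cdot Z$ is the difference of a centered average over independent sites and a martingale. Each has variance at most $|\lambda|^2/N$. So $\E Z=0$, $\E(a\cdot Z)^2\le C/N$ and $\E|Z|^2\le4k/N$. Both claims follow once we show that $\sum_j\E D_j^2\le5k^2/N$.

Under $\E_{j-1}$ the pairs $(g_i^j,z_i-z_i^{j-1})$ are independent and centered, and $|z_i-z_i^{j-1}|\le2/\sqrt N$. Let $\beta_{j,i}=\E_{j-1}[g_i^j(z_i^j-z_i^{j-1})]$. Expand the square and use $\operatorname{tr}P_j=\|P_j\|_F^2\le k$. This gives
\[
\E_{j-1}D_j^2\le\Big(\sum_i(P_j)_{ii}\beta_{j,i}\Big)^2+\frac{4k}N\le k\sum_i(P_j)_{ii}\beta_{j,i}^2+\frac{4k}N.
\]
Since $\beta_{j,i}^2\le\E_{j-1}(z_i^j-z_i^{j-1})^2$, we have $\E_{l-1}\sum_{j\ge l}\beta_{j,i}^2\le1/N$. Therefore
\[
\sum_{j,i}\E\big[(P_j)_{ii}\beta_{j,i}^2\big]=\sum_{l,i}\E\Big[(e_i^l)^2\sum_{j\ge l}\beta_{j,i}^2\Big]\le\frac kN.
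\]
Summing the previous bound over $j$ completes the proof.
\end{proof}

\end{document}
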